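# Solving Discounted MDPs Faster than Value Iteration

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a discounted Markov decision process (MDP) with $m$ state-action pairs, $N$ nonzero transition probabilities and horizon $H=1/(1-\gamma)$. Value iteration solves it to high accuracy in time $\tilde O(NH)$. We give an algorithm that runs in time $\tilde O(NH^{2/3})$ on every MDP. To our knowledge, it is the first that is nearly linear in the input size and polynomially sublinear in the horizon.

A second algorithm runs in time $\tilde O(N+mH)$, improving the previous $\tilde O(N+mH^2)$. Given only a generative model, it attains the minimax sample complexity at every accuracy, with matching running time and $\tilde O(m)$ memory. This second algorithm adapts the amortized error analysis of AdaSpider to dynamic programming.

## 1. Introduction

An MDP has $n$ states, $m$ state-action pairs, costs $c(s,a)\in[0,1]$, a transition matrix $P$ with $N$ nonzeros, and a discount factor $\gamma\in(0,1)$. Thus $n\le m\le N$. Put $H=1/(1-\gamma)$. A policy is *$\varepsilon$-optimal* if its expected discounted cost is within $\varepsilon$ of optimal from every state. All policies we output are deterministic and stationary.

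Time counts real arithmetic operations, including $\exp$ and $\log$. The notation $\tilde O$ hides powers of $\log(mH/(\varepsilon\delta))$ and $\log H$, where $\delta$ is the failure probability.

### Previous results

| Method | Time |
|---|---|
| Value iteration | $\tilde O(NH)$ |
| Sidford, Wang, Wu, Ye [2] | $\tilde O(N+mH^3)$ |
| Jin, Karmarkar, Sidford, Wang [3] | $\tilde O(N+mH^2)$ |
| The trade-off of [4], optimized | $\tilde O(N+\sqrt{Nm}\,H)$ |
| Interior point methods [5, 6] | $\tilde O(N\sqrt n+n^{2.5})$, $\tilde O(mn+n^{2.5})$ |

Graur, Sidford and Tu [7] recently gave faster reductions from exact to approximate solving.

Every bound in the table is either at least linear in $H$ or superquadratic in $n$. For sparse MDPs with $N=O(m)$, none of the sampling methods improves on value iteration. Momentum alone does not help: first-order methods that repeatedly apply the Bellman operator need $\Omega(H)$ iterations in the worst case [8]. This leaves open whether a general MDP can be solved in time $\tilde O(NH^{1-\Omega(1)})$.

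With a *generative model*, $P$ is accessible only by sampling a next state for a chosen pair, at unit cost. The minimax sample complexity is $\tilde\Theta(mH^3/\varepsilon^2)$ [9, 10]. The algorithm of [3] uses $\tilde O(m(H^3/\varepsilon^2+H^2))$ samples and time and $O(m)$ memory. This is optimal only for $\varepsilon\lesssim\sqrt H$, and [3] asks whether the gap between low-memory and model-based methods can be closed.

### New results

Each algorithm below returns an $\varepsilon$-optimal policy with probability at least $1-\delta$, for any $\varepsilon\in(0,H]$.

**Theorem 1.** Given $P$, the MDP can be solved in time $\tilde O(NH^{2/3})$.

**Theorem 2.** Given $P$, the MDP can be solved in time $\tilde O(N+mH)$.

**Theorem 3.** Given a generative model, the MDP can be solved with $\tilde O(mH^3/\varepsilon^2)$ samples and time and $O(m\log(2H))$ words of memory.

Theorem 1 answers the first question. We do not claim that the exponent $2/3$ is optimal. Theorem 2 dominates the first four rows of the table, and Theorem 1 improves on Theorem 2 when $N/m\ll H^{1/3}$.

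Theorem 3 is a by-product of Theorem 2 and closes the gap left in [3]. Zurek and Chen [11] very recently obtained optimal model-free sample complexity for average-reward MDPs. We have not compared techniques with theirs, and the sample and memory bounds of Theorem 3 may overlap with their work. Our main claims are the running times in Theorems 1 and 2.

### The idea and its sources

AdaSpider [1] updates a gradient estimate from the increments of its own path, as SPIDER [12] does. Unlike SPIDER, it does not try to make every error small. It charges each error to an increment of the path, and uses self-limiting steps so that the *sum* of the charges is small. We use this principle, though not AdaSpider's step-size formula, in Section 4, and the analysis in Section 3 resembles it.

* In Section 3, we predict the next iterate from the last increment. We construct a path on which the step at each state can only decrease, and the prediction error equals that decrease. The errors therefore telescope at every state, and repairing them locally is cheap in total.
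* In Section 4, we use a path-integrated sampling estimator. Its error can be large at individual states and times. Along a trajectory of the MDP, however, the cumulative error satisfies a self-bounding inequality.

We also borrow the following tools:

* proximal reduction to a smaller discount factor [4, 13];
* the view of (soft) policy iteration as Newton's method [14, 15];
* local push operations [16] and directed Laplacian solvers [17, 18];
* truncated updates with recursive sampling [3] and nested batch sizes [19];
* total-variance arguments [9] and scaling with reduced costs [20].

## 2. Notation

Norms are sup norms. Inequalities and scalar functions act coordinatewise, and a scalar in a vector expression denotes a constant vector.

For $x\in\mathbb R^n$ put
$$(px)(s,a)=\gamma\sum_{s'}P(s'|s,a)\,x(s'),\qquad (Bx)(s)=\min_a\,(c+px)(s,a).$$
In an expression indexed by pairs, $x$ stands for $(s,a)\mapsto x(s)$.

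For any real cost vector $c$, the value $V^\pi_c=(\mathrm{Id}-\gamma P^\pi)^{-1}c^\pi$ is linear and monotone in $c$. The optimal value $V^*_c=\min_\pi V_c^\pi$ is the fixed point of $B$. If $\|x-Bx\|\le r$ and $\pi$ is greedy for $x$, then by contraction both $V_c^\pi$ and $V^*_c$ are within $Hr$ of $x$. So $\pi$ is $2Hr$-optimal.

We use one nontrivial external result.

**Fact (Cohen et al. [17, 18]).** Let $M\ge0$ be an $n\times n$ matrix with row sums at most $1$ and at most $N$ nonzeros, where $N\ge n$. Let $\lambda,\xi,\delta\in(0,1)$. Given $b$, one can compute with probability $1-\delta$ a vector $y$ with
$$\|((1+\lambda)\mathrm{Id}-M)y-b\|\le\xi\|b\|$$
in time $N\log^{O(1)}(2n/(\lambda\xi\delta))$.

This is their nearly linear time solver for row diagonally dominant systems. The condition number here is polynomial in $n/\lambda$, so the choice of error norm affects only logarithms. The residual can be checked, so repetition boosts the success probability.

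## 3. Proof of Theorem 1

It suffices to prove the following.

**Proposition 4.** Given $x_0$ with $\|x_0-Bx_0\|\le r$, one can compute $x$ with $\|x-Bx\|\le r/2$ in time $\tilde O(NH^{2/3})$. The costs may be arbitrary reals.

Indeed, $x=0$ has residual at most $1$. After $\lceil\log_2(2H/\varepsilon)\rceil$ applications, the greedy policy is $\varepsilon$-optimal. We divide the failure probability among all linear solves and assume that they succeed.

By rescaling $c$ and $x_0$, assume $r=1$. Set
$$K=\lceil H^{2/3}\rceil,\qquad w=\frac HK,\qquad \lambda=\frac1{8w},\qquad \tau=\frac1{8\ln(2m)}.$$
Then $1/2\le w\le H^{1/3}$ and $\lambda\le1/4$.

### 3.1 The smoothed proximal operator

Define
$$(B_\tau x)(s)=-\tau\ln\sum_a e^{-(c+px)(s,a)/\tau},\qquad \Phi(x)=(1+\lambda)x-B_\tau x .$$
The map $B_\tau$ is monotone and coordinatewise concave, and $B_\tau(x+t)=B_\tau x+\gamma t$ for scalars $t$. Moreover,
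$$0\le Bx-B_\tau x\le 1/8. \tag{1}$$
Hence $\Phi$ is coordinatewise convex and $3$-Lipschitz, and
$$\Phi(x+t)=\Phi(x)+(\lambda+1/H)\,t. \tag{2}$$

By the contraction principle, $\Phi$ is a bijection. It also satisfies a comparison principle: for scalars $t\ge0$,
$$\Phi(x)\le\Phi(x')+t\quad\Longrightarrow\quad x\le x'+t/\lambda. \tag{3}$$
To see this, suppose that $x-x'$ has a positive maximum $\mu$, attained at $s$. Then $B_\tau x\le B_\tau x'+\gamma\mu$, so $\Phi(x)(s)-\Phi(x')(s)\ge\lambda\mu$.

Let $\pi_x(a|s)\propto e^{-(c+px)(s,a)/\tau}$ and $M_x(s,s')=\gamma\sum_a\pi_x(a|s)P(s'|s,a)$. The Jacobian of $\Phi$ is
$$A_x=(1+\lambda)\mathrm{Id}-M_x .$$
It can be formed in time $O(N)$, and the Fact applies to it. By the Neumann series, $A_x^{-1}$ is nonnegative with row sums at most $1/\lambda$.

### 3.2 A path whose prediction errors telescope

Let $b=Bx_0-x_0$, so that $\|b\|\le1$. Put
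$$x_{-1}=x_0-w,\qquad f_k=\Phi(x_0)-\lambda x_{-1}+\frac kK\,b,$$
and define $x_1,\dots,x_K$ by
$$\Phi(x_k)=\lambda x_{k-1}+f_k. \tag{4}$$
Equation (4) also holds for $k=0$. Write $v_k=x_k-x_{k-1}$ for the step. The error of predicting $x_{k+1}$ from the last step is
$$z_k=(2x_k-x_{k-1})-x_{k+1}=v_k-v_{k+1}.$$

**Lemma 5.**

1. For $0\le k<K$, we have $\Phi(2x_k-x_{k-1})\ge\Phi(x_{k+1})$, and hence $z_k\ge0$.
2. At every state, $\sum_{k=0}^{K-1}z_k\le2w$.
3. $\|x_K-Bx_K\|\le3/8$.

*Proof.* **Part 1.** The second assertion follows from the first by (3). For $k=0$, equation (2) and $w/H=1/K$ give
$$\Phi(x_0+w)=\lambda x_0+f_0+1/K\ge\lambda x_0+f_1=\Phi(x_1).$$
For $k\ge1$, use convexity, the fact that $f_k$ is affine in $k$, and $z_{k-1}\ge0$:
$$\begin{aligned}\Phi(2x_k-x_{k-1})&\ge2\Phi(x_k)-\Phi(x_{k-1})\\&=\lambda(2x_{k-1}-x_{k-2})+f_{k+1}\\&\ge\lambda x_k+f_{k+1}=\Phi(x_{k+1}).\end{aligned}$$

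**Part 2.** We show by induction that $v_k\ge-w$. We have $v_0=w$. If $v_k\ge-w$, then
$$\Phi(x_k-w)=\lambda(x_{k-1}-w)+f_k-1/K\le\lambda x_k+f_{k+1}=\Phi(x_{k+1}),$$
so $v_{k+1}\ge-w$ by (3). Therefore $\sum_kz_k=v_0-v_K\le2w$.

**Part 3.** By (4) and the definition of $f_K$,
$$x_K-B_\tau x_K=f_K-\lambda v_K=(Bx_0-B_\tau x_0)+\lambda\sum_kz_k .$$
By (1) and parts 1 and 2, every coordinate lies in $[0,3/8]$. By (1) again, every coordinate of $x_K-Bx_K$ lies in $[-1/8,3/8]$. ∎

The lemma does not make $\|z_k\|$ small, since a different state may have a large error at each step. To exploit part 2, we need a solver for (4) whose cost is a sum over states.

### 3.3 A Newton radius independent of the horizon

A sup-norm analysis shows that Newton's method for $\Phi$ converges when its steps have size $O(\lambda\tau)$. The next lemma enlarges this radius to order $\tau$. The reason is that the second-order error is a variance, and these variances telescope.

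**Lemma 6.** Suppose $0\le y\le\beta\le\tau/8$ and $A_xy\ge0$. Let $x'=x-y$ and
$$q=\Phi(x')-\Phi(x)+A_xy.$$
Then $q\ge0$ and $A_{x'}^{-1}q\le2\beta^2/\tau$.

*Proof.* Put $M'=M_{x'}$ and $W=M'(y^2)-(M'y)^2$. Fix a state $s$. Let $Y_a=(py)(s,a)\in[0,\beta]$. For $t\in[0,1]$, let $\pi_t=\pi_{x-ty}(\cdot|s)$ and
$$\psi(t)=(B_\tau x)(s)-\big(B_\tau(x-ty)\big)(s)=\tau\ln\mathbb E_{\pi_0}e^{tY/\tau}.$$
Then
$$\psi'(t)=(M_{x-ty}\,y)(s),\qquad \psi''(t)=\frac{\operatorname{Var}_{\pi_t}Y}{\tau},\qquad q(s)=\psi(1)-\psi'(0).$$

We have $\pi_t\le e^{\beta/\tau}\pi_1\le2\pi_1$. Also $Y_a^2\le p(y^2)(s,a)$ by Jensen's inequality. Hence
$$\operatorname{Var}_{\pi_t}Y\le\mathbb E_{\pi_t}(Y-\mathbb E_{\pi_1}Y)^2\le2\operatorname{Var}_{\pi_1}Y\le2W(s).$$
Integrating $\psi''$, and using $A_xy\ge0$, gives
$$0\le q\le W/\tau,\qquad M'y\le M_xy+2W/\tau\le(1+\lambda)y+2W/\tau. \tag{5}$$

Let $\phi(t)=2\beta t-t^2$ on $[0,\beta]$, and $\phi(t)=\beta^2$ for $t>\beta$. This function is concave, nondecreasing and $2\beta$-Lipschitz, with $\phi(0)=0$. So (5) implies
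$$\phi(M'y)\le(1+\lambda)\phi(y)+4\beta W/\tau\le(1+\lambda)\phi(y)+W/2 .$$
Both $y$ and $M'y$ lie in $[0,\beta]$, so $M'\phi(y)=\phi(M'y)-W$. Therefore
$$A_{x'}\phi(y)=(1+\lambda)\phi(y)-\phi(M'y)+W\ge W/2\ge\tau q/2 .$$
Apply the nonnegative matrix $A_{x'}^{-1}$ and use $\phi\le\beta^2$. ∎

### 3.4 A solver that pays state by state

Let $d(s)$ be one plus the number of pairs with a positive probability of moving to $s$. Then $\sum_sd(s)\le2N$.

**Lemma 7.** Let $\kappa\in(0,1)$ and $x^\star=\Phi^{-1}(g)$. Given $\tilde x$ with $\Phi(\tilde x)\ge g+\kappa$, one can compute $\hat x$ with $\|\hat x-x^\star\|\le\kappa$. The cost is $O(\log(1/(\lambda\kappa)))$ linear solves and passes over $P$, plus time
$$O\Big(\frac1{\lambda\tau}\sum_sd(s)\,(\tilde x-x^\star)(s)\Big).$$
Each solve needs relative accuracy only polynomially small in $\lambda\tau\kappa$.

*Proof.* Put $G=\Phi-g$ and $\zeta=\lambda\tau/8$. Start at $x=\tilde x$.

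**Push phase.** While some state has $G(x)(s)>\zeta$, decrease $x(s)$ by $\zeta/4$.

A push lowers $G(x)(s)$ by at most $(1+\lambda)\zeta/4\le\zeta/2$, and it lowers no other coordinate of $G(x)$. Thus $G(x)\ge\min(\kappa,\zeta/2)$ throughout, and $x\ge x^\star$ by (3). State $s$ is therefore pushed at most $4(\tilde x-x^\star)(s)/\zeta$ times.

Maintain the values $(c+px)(s,a)$, the sum of exponentials at each state, and a list of the states with $G(x)(s)>\zeta$. After $O(N)$ initialization, a push at $s$ takes time $O(d(s))$. This gives the stated time.

**Newton phase.** Let $x^{(0)}$ be the result of the push phase. Put
$$\kappa_i=2^{-i}\min(\kappa,\zeta/4),\qquad \beta_i=2^{-i}\tau/8.$$
We maintain the invariants
$$G(x^{(i)})\ge\kappa_i,\qquad A_{x^{(i)}}^{-1}G(x^{(i)})\le\beta_i. \tag{6}$$
They hold for $i=0$, because $G(x^{(0)})\le\zeta=\lambda\beta_0$.

At step $i$, apply the Fact with right-hand side $G(x^{(i)})-3\kappa_i/4$ and absolute accuracy $\kappa_i/4$. This gives $y$ with
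$$G(x^{(i)})-\kappa_i\le A_{x^{(i)}}y\le G(x^{(i)})-\kappa_i/2 .$$
Set $x^{(i+1)}=x^{(i)}-y$. By (6), $A_{x^{(i)}}y\ge0$ and $0\le y\le\beta_i$, so Lemma 6 applies. With $q\ge0$ as defined there,
$$\kappa_i/2+q\le G(x^{(i+1)})\le\kappa_i+q.$$
The left inequality gives the first invariant. The right inequality gives the second:
$$A_{x^{(i+1)}}^{-1}G(x^{(i+1)})\le\frac{\kappa_i}\lambda+\frac{2\beta_i^2}\tau\le\frac{\beta_i}4+\frac{\beta_i}4=\beta_{i+1}.$$

Finally, (6) implies $\|G(x^{(i)})\|\le3\beta_i$. By (3), $\|x^{(i)}-x^\star\|\le3\beta_i/\lambda$, which is at most $\kappa$ after $O(\log(1/(\lambda\kappa)))$ steps. ∎

### 3.5 Proof of Proposition 4

Let $\kappa=1/(100K^2)$, $\hat x_{-1}=x_{-1}$ and $\hat x_0=x_0$. For $k=0,\dots,K-1$, obtain $\hat x_{k+1}$ from Lemma 7 with
$$g_k=\lambda\hat x_k+f_{k+1},\qquad \tilde x_k=2\hat x_k-\hat x_{k-1}+w/K .$$
Return $\hat x_K$.

**Correctness.** We show by induction that each call is valid and that $\|\hat x_k-x_k\|\le k\kappa$ for $k\ge0$.

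By the induction hypothesis, $2\hat x_k-\hat x_{k-1}$ is within $3K\kappa$ of $2x_k-x_{k-1}$. Also $g_k$ is within $\lambda k\kappa$ of $\Phi(x_{k+1})$. Lemma 5(1), the Lipschitz bound and (2) then give
$$\Phi(\tilde x_k)\ge g_k-10K\kappa+\frac{\lambda w}K=g_k+\frac1{40K}\ge g_k+\kappa .$$
So the call is valid. By (3), $\|\Phi^{-1}(g_k)-x_{k+1}\|\le k\kappa$, and the induction follows.

By Lemma 5(3),
$$\|\hat x_K-B\hat x_K\|\le3/8+2K\kappa\le1/2.$$

**Time.** The same error bounds give
$$\tilde x_k-\Phi^{-1}(g_k)\le z_k+w/K+4K\kappa\le z_k+2w/K.$$
By Lemma 5(2), these vectors sum to at most $4w$ at every state. All the pushes together therefore take time
$$O\big(Nw/(\lambda\tau)\big)=\tilde O(Nw^2).$$
The linear solves and passes take time $\tilde O(NK)$. Both $w^2$ and $K$ are $O(H^{2/3})$. This proves Proposition 4 and Theorem 1. ∎

## 4. Proofs of Theorems 2 and 3

This section is independent of Section 3 and uses no linear solver.

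Add a cemetery state $\bot$, where every value vector is $0$. A *sample* for a pair $(s,a)$ equals $\bot$ with probability $1-\gamma$ and is otherwise drawn from $P(\cdot|s,a)$. The value of $y$ at a sample has mean $py$ and variance
$$\operatorname{var}(y)=p(y^2)-(py)^2.$$
When $P$ is known, alias tables provide samples in constant time after $O(N)$ preprocessing.

The *reduced cost* of $x$ is $c^x=c+px-x$. Telescoping gives $V^\pi_{px-x}=-x$, and so
$$V^\pi_{c^x}=V^\pi_c-x\quad\text{for every }\pi. \tag{7}$$
Call $x$ *feasible* if $c^x\ge0$. The vector $V_c^*$ is feasible, and by (7) every feasible $x$ satisfies $x\le V^*_c$.

### 4.1 Two elementary lemmas

**Lemma 8.** Let $x$ and $x+\Delta$ be feasible, with $0\le\Delta\le R$. Then
$$\operatorname{var}(\Delta)\le p(\Delta^2)-\Delta^2+2R\,c^x .$$

*Proof.* Write
$$\operatorname{var}(\Delta)=p(\Delta^2)-\Delta^2+(\Delta-p\Delta)(\Delta+p\Delta).$$
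Now use $\Delta-p\Delta=c^x-c^{x+\Delta}\le c^x$, together with $0\le\Delta+p\Delta\le2R$ and $c^x\ge0$. ∎

**Lemma 9.** Let $0\le y\le R$, $\alpha\in(0,1]$ and $h,L\ge1$. With $O(hL/\alpha^2)$ samples and $O(1)$ memory per pair, one can compute $\ell$ such that
$$0\le py-\ell\le\alpha\Big(\frac{\operatorname{var}(y)}R+\frac Rh\Big)$$
with probability at least $1-2me^{-L}$.

*Proof.* Fix a pair, and let $\mu$ and $\sigma^2$ be the mean and variance of $y$ at a sample. Let $Y,Y'$ be the values of $y$ at two independent samples. Put
$$\theta=\frac{\alpha}{4R},\qquad Z=Y-\theta(Y-Y')^2.$$
Then $\mathbb EZ=\mu-2\theta\sigma^2$ and $|Z-\mathbb EZ|\le2R$. Since $\mathbb E(Y-Y')^4\le2R^2\sigma^2$,
$$\operatorname{Var}Z\le(\sigma+\sqrt2\,\theta R\sigma)^2\le2\sigma^2.$$

Let $\bar Z$ be the average of $k=\lceil8hL/\alpha^2\rceil$ independent copies. By Bernstein's inequality, with probability at least $1-2e^{-L}$,
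$$|\bar Z-\mathbb EZ|\le2\sigma\sqrt{\frac Lk}+\frac{4RL}{3k}\le2\theta\sigma^2+\frac{4RL}{\alpha k}\le2\theta\sigma^2+\frac{\alpha R}{2h}.$$
Take $\ell=\bar Z-\alpha R/(2h)$, and apply a union bound over the pairs. ∎

### 4.2 Halving the error with $\tilde O(H)$ samples per pair

**Proposition 10.** Suppose $c\ge0$ and $V^*_c\le u$. With $\tilde O(mH)$ samples and time and $O(m\log(2H))$ memory, one can compute with probability $1-\delta$ a feasible $x\ge0$ such that $V^*_c-x\le u/2$.

**Algorithm.** Let $\rho=u/H$. Choose $T=2^J\in[4H,8H)$ and put $\alpha=1/(100J)$.

A *block* is an interval $I=(i,i+h]$, where $h\in\{1,2,4,\dots,T/2\}$ and $i\in[0,T)$ is a multiple of $2h$. Its *window* is
$$U_I=\{i+h,\dots,i+2h-1\}.$$
For each $t<T$, the blocks with $t\in U_I$ partition $(0,t]$. They correspond to the ones in the binary expansion of $t$.

Start from $x_0=0$. Once both endpoints of a block $I$ have been computed, put $\Delta_I=x_{i+h}-x_i$. Apply Lemma 9 to $\Delta_I$ with fresh samples and parameters $\alpha$, $h$ and $R=h\rho$. Call the result $\ell_I$. For $t=0,\dots,T-1$, set
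$$\ell_t=\sum_{I:\,t\in U_I}\ell_I,\qquad x_{t+1}(s)=\operatorname{median}\Big\{x_t(s),\ \min_a(c+\ell_t)(s,a),\ x_t(s)+\rho\Big\}.$$
Return $x_T$.

*Proof.* **Resources.** The update ensures $0\le x_{t+1}-x_t\le\rho$. Hence $0\le\Delta_I\le h\rho$, as Lemma 9 requires.

Take $L=\ln(2mT/\delta)$. There are $T/(2h)$ blocks of each length $h$, so each pair uses $O(TJL/\alpha^2)=\tilde O(H)$ samples. It suffices to store one estimate and one earlier iterate for each length.

With probability at least $1-\delta$, all the estimates succeed. Fix such a run for the rest of the proof. Then
$$0\le px_t-\ell_t\le e_t:=\sum_{I:\,t\in U_I}e_I,\qquad e_I:=\alpha\Big(\frac{\operatorname{var}(\Delta_I)}{|I|\rho}+\rho\Big). \tag{8}$$

**Feasibility.** The vector $x_0=0$ is feasible. If $x_t$ is feasible, then for every pair $(s,a)$,
$$x_{t+1}(s)\le\max\{x_t(s),(c+\ell_t)(s,a)\}\le(c+px_t)(s,a)\le(c+px_{t+1})(s,a).$$
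So all iterates are feasible.

**An auxiliary trajectory.** Fix a state $s_T$. Define a random sequence $s_{T-1},\dots,s_0$, using new randomness that appears only in the analysis. Step $t$ leads from $s=s_{t+1}$ to $s_t$ as follows.

* If $s=\bot$, then $s_t=\bot$.
* If $x_{t+1}(s)=x_t(s)+\rho$, the step is a *wait*, and $s_t=s$.
* Otherwise the step is a *move*. Let $a_t$ minimize $(c+\ell_t)(s,\cdot)$, and let $s_t$ be a sample for $(s,a_t)$.

For a function $\varphi$ on pairs, write
$$\langle\varphi\rangle_t=\mathbb E\big[\varphi(s_{t+1},a_t)\,\mathbf 1\{\text{step }t\text{ is a move}\}\big].$$
For every fixed vector $y$,
$$\langle py-y\rangle_t=\mathbb E\,y(s_t)-\mathbb E\,y(s_{t+1}). \tag{9}$$

Let $X_t=\mathbb E\,x_t(s_t)$ and $E_t=\langle e_t\rangle_t$. On a move, the update rule and (8) give $x_{t+1}(s)\ge(c+px_t-e_t)(s,a_t)$. Hence
$$X_{t+1}-X_t\ge\langle c\rangle_t+\rho\Pr(\text{step }t\text{ is a wait})-E_t. \tag{10}$$

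**The cumulative error bounds itself.** Fix a block $I=(i,i+h]$ and put $R=h\rho$. Sum (10), and (9) with $y=x_i$, over its window:
$$\begin{aligned}\sum_{t\in U_I}\langle c^{x_i}\rangle_t&\le\sum_{t\in U_I}E_t+\mathbb E(x_{i+2h}-x_i)(s_{i+2h})-\mathbb E(x_{i+h}-x_i)(s_{i+h})\\&\le\sum_{t\in U_I}E_t+2R .\end{aligned}$$
Lemma 8, together with (9) for $y=\Delta_I^2$, now gives
$$\sum_{t\in U_I}\langle\operatorname{var}(\Delta_I)\rangle_t\le R^2+2R\sum_{t\in U_I}\langle c^{x_i}\rangle_t\le5R^2+2R\sum_{t\in U_I}E_t .$$
By the definition of $e_I$,
$$\sum_{t\in U_I}\langle e_I\rangle_t\le\alpha\Big(6h\rho+2\sum_{t\in U_I}E_t\Big).$$

Blocks of equal length have disjoint windows, and there are $J$ lengths. Summing over all blocks, the total error $E=\sum_tE_t$ satisfies
$$E\le\alpha J(3T\rho+2E)\le\frac{24u+2E}{100}.$$
Thus $E\le u/4$.

**Conclusion.** Since $V^*_c$ is feasible, (9) gives
$$\sum_t\langle c\rangle_t\ge V_c^*(s_T)-\mathbb E\,V_c^*(s_0).$$
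Let $\omega$ be the number of waits. Summing (10) over $t$ yields
$$V^*_c(s_T)-x_T(s_T)\le\mathbb E\big[V^*_c(s_0)-\rho\,\omega\big]+u/4 .$$

The quantity in brackets is at most $u$. It is positive only if $s_0\ne\bot$ and $\omega<H$. In that event the trajectory has survived more than $3H$ moves. Each move leads to $\bot$ with probability $1-\gamma$, so the event has probability at most $\gamma^{3H}\le e^{-3}<1/4$.

The right side is therefore at most $u/2$. Since $s_T$ was arbitrary, the proof is complete. ∎

### 4.3 From halving to a policy

Put
$$\nu=\lceil\log_2(4H^2/\varepsilon)\rceil,\qquad \eta=\frac1{12\nu},\qquad u_i=2^{-i}H,\qquad c_0=c.$$
For $i=0,\dots,\nu-1$, apply Proposition 10 to $(c_i,u_i)$ and call the output $y_i$. Let $g_i=c_i+py_i-y_i\ge0$. Define the next cost vector as follows.

* **Known $P$.** Set $c_{i+1}=g_i$, computed in time $O(N)$.
* **Generative model.** Apply Lemma 9 to $y_i$ with $R=u_i$, $h=H$ and $\alpha_i=\eta\min(1,\varepsilon/u_i)$, obtaining $\ell$. Set $c_{i+1}=\max(0,\,c_i+\ell-y_i)$.

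Output a policy with $\pi(s)\in\arg\min_ac_\nu(s,a)$. Divide the failure probability among all the calls, and assume that they succeed.

**The calls are valid.** Suppose $c_i\ge0$ and $V^*_{c_i}\le u_i$, which holds for $i=0$. Then $0\le y_i\le u_i$ by feasibility. In both settings,
$$0\le c_{i+1}\le g_i,\qquad g_i-c_{i+1}\le\alpha_i\Big(\frac{\operatorname{var}(y_i)}{u_i}+\frac{u_i}H\Big). \tag{11}$$
By (7), $V^*_{c_{i+1}}\le V^*_{c_i}-y_i\le u_{i+1}$, so the hypothesis persists.

**Accuracy.** Let $D_i=\|V^\pi_{c_i}-V^*_{c_i}\|$. Since $c_\nu\ge0$, we have $c_\nu(s,\pi(s))\le V^*_{c_\nu}(s)\le u_\nu$. Hence $D_\nu\le Hu_\nu\le\varepsilon/4$.

Apply Lemma 8 to the feasible vectors $0$ and $y_i$, and use $V^\pi_{p(y_i^2)-y_i^2}=-y_i^2\le0$. This gives
$$V^\pi_{\operatorname{var}(y_i)}\le2u_iV^\pi_{c_i}\le2u_i(D_i+u_i).$$
Combining this with (7) and (11),
$$D_i\le D_{i+1}+\|V^\pi_{g_i-c_{i+1}}\|\le D_{i+1}+\alpha_i(2D_i+3u_i)\le D_{i+1}+2\eta D_i+3\eta\varepsilon .$$
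These inequalities are deterministic consequences of (11), so it does not matter that $\pi$ depends on the samples. Unrolling them,
$$D_0\le(1-2\eta)^{-\nu}(D_\nu+3\nu\eta\varepsilon)\le\frac65\cdot\frac\varepsilon2<\varepsilon .$$

**Resources.** With known $P$, each of the $\nu$ rounds takes time $\tilde O(N+mH)$. This proves Theorem 2.

With a generative model, $1/\alpha_i\le12\nu H/\varepsilon$ because $\varepsilon\le H$. Each round therefore takes
$$\tilde O(mH+mH/\alpha_i^2)=\tilde O(mH^3/\varepsilon^2)$$
samples and time. Only $c_i$ is kept between rounds. This proves Theorem 3. ∎
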